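\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\cc{\mathbb{C}}
\newcommand\rr{\mathbb{R}}
\newcommand\zz{\mathbb{Z}}
\newcommand\aaa{\mathbb{A}}
\newcommand\mm{\mathbf{M}}
\newcommand\nn{\mathbf{N}}
\newcommand\ms{\mathbf{M}^{\textup{st}}}
\newcommand\mb{\mathbf{M}_{\textup{B}}}
\newcommand\mdr{\mathbf{M}_{\textup{DR}}}
\newcommand\mdol{\mathbf{M}_{\textup{Dol}}}
\newcommand\mhod{\mathbf{M}_{\textup{Hod}}}
\DeclareMathOperator{\homo}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
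\DeclareMathOperator{\id}{id}

\title[Algebraicity of hyperk\"ahler subvarieties]{Algebraicity of hyperk\"ahler subvarieties of moduli spaces of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a hyperk\"ahler subvariety of the moduli space of local systems of any rank on a smooth projective variety is algebraic for all three of the Betti, de Rham and Dolbeault structures as soon as it is algebraic for one of them. The proof combines a volume criterion for algebraicity, a uniform estimate for the gradient of the energy of harmonic bundles, and a Liouville theorem for quaternionic plurisubharmonic functions.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a connected smooth complex projective variety and $G$ a complex reductive group. Write
$$\mb=\homo(\pi_1(X),G)/\!\!/G$$
for the character variety, $\mdr$ for the moduli space of flat $G$-bundles, and $\mdol$ for the moduli space of semistable $G$-Higgs bundles with vanishing rational Chern classes \cite{s3}. These are three algebraic structures on one topological space $\mm$. The identification of $\mb$ with $\mdr$ is analytic but in general not algebraic, and the identification with $\mdol$ is in general not even analytic. We call a closed subset $Z\subset\mm$ a {\it hyperk\"ahler subvariety} if it is an irreducible analytic subset of both $\mb$ and $\mdol$. The components of the cohomology jump loci are examples. In gauge theory, hyperk\"ahler subvarieties appear as the supports of $(B,B,B)$-branes \cite{kw}.

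For $G=\cc^*$, Simpson \cite{s2} proved that an irreducible closed subset which is algebraic for two of the three structures is a translate of a subgroup, and is algebraic for the third. In higher rank there is no group law, but one can still ask whether algebraicity passes from one structure to the others. We answer this question for hyperk\"ahler subvarieties.

\begin{theorem}\label{main}
Let $Z\subset\mm$ be a hyperk\"ahler subvariety. If $Z$ is algebraic in one of $\mb$, $\mdr$, $\mdol$, then it is algebraic in all three.
\end{theorem}

In particular, a closed algebraic subset of $\mdol$ which is merely analytic in $\mb$ is cut out by regular functions on the character variety. The hypothesis of the theorem cannot be dropped, see Remark \ref{example}. The group $\cc^*$ acts on $\mm$ by scaling the Higgs field. Although this action is not holomorphic on $\mb$, we obtain:

\begin{cor}\label{cor}
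(a) An irreducible closed analytic subset of $\mb$ which is stable under the unit circle of $\cc^*$ is algebraic in $\mb$, $\mdr$ and $\mdol$.

(b) Let $Z$ be an algebraic hyperk\"ahler subvariety. Then $tZ$ is algebraic for all three structures for every $t\in\cc^*$, and so is the $\cc^*$-stable set $\lim_{t\to0}tZ$.
\end{cor}

The Betti--de Rham part of Simpson's theorem was reproved by Oswal \cite{o} and strengthened by Pila and Tsimerman \cite{pt}, still in rank one. In higher rank, subsets compatible with several structures are studied in \cite{s2}, \cite{bw} and \cite{bbt}, and rank two jump loci in \cite{t}. There, algebraicity is part of the definition or comes from the way the subsets are constructed. We do not know of an earlier result that transfers algebraicity for arbitrary hyperk\"ahler subvarieties in rank greater than one.

Theorem \ref{main} reduces to the case of curves, where we show that all three kinds of algebraicity are equivalent to one metric condition. Let $E=\frac12\|\Phi\|^2$ be the energy of the Higgs field, and measure volumes with Hitchin's metric on the stable locus $\ms\subset\mm$.

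\begin{theorem}\label{volume}
Let $X$ be a curve of genus at least three and $G$ a product of general linear groups. Let $Z$ be a hyperk\"ahler subvariety of complex dimension $2m$ which meets $\ms$, and let $Z^\circ$ be the smooth locus of $Z\cap\ms$. For each of the three structures, $Z$ is algebraic if and only if there is a constant $C$ such that
\begin{equation}\label{V}\tag{V}
\vol\big(Z^\circ\cap\{E\le r\}\big)\le C(1+r)^m\qquad\text{for all }r\ge0.
\end{equation}
\end{theorem}

Section 2 contains the reduction to curves and the estimate $|\nabla E|^2=2E+O(1)$. In Section 3 we show that algebraicity for any structure implies \eqref{V}, and that \eqref{V} implies Betti algebraicity. This part follows the volume criteria of Stoll and Bishop \cite{bi} and of Demailly \cite{de}. The way back from \eqref{V} to $\mdr$ and $\mdol$ is harder. Verbitsky \cite{v} proved that deformations of a hyperk\"ahler subvariety of a compact hyperk\"ahler manifold remain hyperk\"ahler. In Section 4 we derive from \eqref{V} a Liouville theorem that replaces compactness. In Section 5 we use it to show that $Z$ remains hyperk\"ahler when it is rescaled in the moduli space of $\lambda$-connections, and this controls $Z$ at infinity.

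Our method needs analyticity in $\mdol$. It says nothing about subsets that are only assumed to be algebraic in $\mb$ and $\mdr$.

\section{The energy function}
The irreducible components of a complex space depend only on its topology, because a closed subset of topological codimension two does not disconnect a manifold. So if a closed subset of $\mm$ is analytic in $\mb$ and in $\mdol$, its components are the same for both structures and are hyperk\"ahler subvarieties.

Call a map $p:\mm'\to\mm$ of moduli spaces {\it finite} if it is a morphism for each of the three structures, and is proper with finite fibers. If $Z'\subset\mm'$ is a hyperk\"ahler subvariety, then so is $p(Z')$. Since $Z'$ is a component of $p^{-1}(p(Z'))$, it is algebraic for a given structure if and only if $p(Z')$ is.

An inclusion of reductive groups induces a finite map \cite[II, \S9]{s3}. In particular, the direct sum maps are finite. For $G=\GL_n$, pull-back to a curve whose fundamental group surjects onto $\pi_1(X)$ is also finite, being a closed embedding on $\mb$. Such a curve exists with genus at least three: take a complete intersection curve and, if necessary, a ramified double cover of it.

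From now on, $X$ is a curve of genus $g\ge3$ and $G$ is a product of general linear groups. The open set $\ms$ consists of the tuples of irreducible local systems. We say that $Z$ is {\it generically stable} if it meets $\ms$. Each point of $\mm$ is the image of a stable point under one of finitely many direct sum maps. By the Baire theorem, every hyperk\"ahler subvariety is therefore the image of a generically stable one under a direct sum map. So Theorem \ref{volume} implies Theorem \ref{main}.

We recall the geometry of $\ms$ from \cite{h1}. It is a hyperk\"ahler manifold, with Dolbeault structure $I$, Betti structure $J$, and $K=IJ$. For a complex structure $L$ in the twistor sphere we put $\omega_L=\langle L\,\cdot,\cdot\rangle$ and $d^c_Lf=\langle L\nabla f,\cdot\rangle$. The function $E=\frac12\|\Phi\|^2$, taken with the $L^2$ norm that defines the metric, is continuous and proper on $\mm$. Set
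$$Y=\nabla E,\qquad \xi=IY,\qquad H=\nabla Y.$$
The vector field $\xi$ generates the circle action $\Phi\mapsto e^{i\theta}\Phi$, which multiplies $\omega_J+i\omega_K$ by $e^{i\theta}$. We have $\iota_\xi\omega_I=-dE$, $\iota_\xi\omega_J=-d^c_KE$ and $\iota_\xi\omega_K=d^c_JE$. Hence
\begin{equation}\label{pot}
dd^c_JE=\omega_J,\qquad dd^c_KE=\omega_K.
\end{equation}
In terms of the Hessian $H$, this says $HJ+JH=J$ and $HK+KH=K$. It follows that $H$ commutes with $I$, and that $I(1-2H)$ commutes with $I,J,K$. Thus the closed form
$$F=\omega_I-dd^c_IE=\langle I(1-2H)\,\cdot,\cdot\rangle$$
has type $(1,1)$ for every $L$. This form was introduced by Haydys \cite{ha}.

Conversely, on any hyperk\"ahler manifold, \eqref{pot} implies that $I\nabla E$ is a Killing field which preserves $\omega_I$ and rotates $\omega_J+i\omega_K$ with unit speed. Since \eqref{pot} restricts to hyperk\"ahler submanifolds, each of them carries such a field, formed with the gradient of the restriction of $E$. A hyperk\"ahler submanifold is also totally geodesic \cite{v}: its second fundamental form $\alpha$ is symmetric and bilinear for $I$ and for $J$, so $IJ\alpha=JI\alpha$.

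Next, let $\lambda:\mhod\to\aaa^1$ be the moduli space of semistable $\lambda$-connections of degree zero. Its fibers over $0$ and $1$ are $\mdol$ and $\mdr$, and $\cc^*$ acts on it by scaling. We use the following results of Deligne and Simpson \cite[\S\S4, 9, 11]{s4}.

\begin{enumerate}
\item[(S1)] Sending a harmonic bundle and $\lambda\in\cc$ to $(\bar\partial+\lambda\Phi^*,\lambda\partial+\Phi)$ defines a homeomorphism $\tau:\mm\times\cc\to\mhod$, with $e^{i\theta}\tau(z,\lambda)=\tau(e^{i\theta}z,e^{i\theta}\lambda)$. On $\ms\times\cc$ it is biholomorphic for the twistor complex structure.
\item[(S2)] \'Etale locally on the source, $\mhod\to\aaa^1$ is a product.
\item[(S3)] Let $\nn$ be $\mhod$, or $\mdol\times\aaa^1$ with the diagonal action. The points $q\in\nn$ for which $tq$ has no limit as $t\to\infty$ form an open set, which has a proper geometric quotient by $\cc^*$.
\end{enumerate}

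Let $Z$ be generically stable. A point of $Z\cap\ms$ is smooth for $I$, or for $J$, exactly when $Z$ is a $C^\infty$ submanifold near it. So $Z^\circ$ is a connected hyperk\"ahler submanifold, dense in $Z$, and $d=\dim_\cc Z$ is even. We write $d=2m$.

\begin{lemma}\label{twistor}
The components of $Z\setminus Z^\circ$ are hyperk\"ahler subvarieties of dimension at most $d-2$. The set $\tau(Z\times\cc)$ is analytic in $\mhod$.
\end{lemma}
\begin{proof}
The set $Z\setminus Z^\circ$ is analytic for both structures. Its components are finite images of generically stable subvarieties, so their dimensions are even. By induction on $d$, the set $\tau((Z\setminus Z^\circ)\times\cc)$ is analytic, of dimension at most $d-1$. In its complement, $\tau(Z^\circ\times\cc)$ is a closed complex submanifold of dimension $d+1$. Its closure is analytic by the Remmert--Stein theorem.
\end{proof}

In rank one, $|Y|^2=2E$. The following estimate says that in any rank this holds up to a bounded error.

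\begin{prop}\label{gradient}
There is a constant $C_0$ such that $2E-C_0\le|Y|^2\le2E$ on $\ms$.
\end{prop}
\begin{proof}
We may assume $G=\GL_n$. Let $(A,\Phi)$ be a solution of Hitchin's equations on a bundle $V$. The vector $(0,i\Phi)$ is tangent to the space of solutions. It is the orthogonal sum of the harmonic representative of $\xi$ and an infinitesimal gauge transformation $w=(d_A\chi,[\Phi,\chi])$. Hence
$$2E-|Y|^2=\|w\|^2=\operatorname{Re}\int_X\big\langle i\Phi,[\Phi,\chi]\big\rangle .$$
This gives the upper bound. At each point of $X$, a matrix that commutes with $\Phi^*$ is orthogonal to $[\Phi,\chi]$. By Lemma \ref{matrix} there is such a matrix at distance at most $C\delta$ from $\Phi$, where $\delta^2=|\Phi|^2-\sum|\eta_j|^2$ and the $\eta_j$ are the eigenvalues of $\Phi$. Therefore $\|w\|\le C\|\delta\|_{L^2}$, and it remains to bound $\int_X\delta^2$.

Take a connected cover $\pi:X'\to X$ of degree at most $n!$ on which the $\eta_j$ become sections of $\pi^*K_X$. Let $V_k$ be the kernel of
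$$(\Phi-\eta_1)\cdots(\Phi-\eta_k):\ \pi^*V\longrightarrow\pi^*(V\otimes K_X^k).$$
The $V_k$ form a filtration of $\pi^*V$ by $\Phi$-invariant subbundles, and $\Phi$ acts on $V_k/V_{k-1}$ as $\eta_k$. Let $p_k$ be the orthogonal projection onto $V_k$. Then $\delta$ is the norm of the strictly triangular part of $\Phi$, so $\delta^2\le\sum_k|[\Phi,p_k]|^2$. The Chern--Weil formula \cite[Lemma 3.2]{s1} gives
$$\int_{X'}\big(|\bar\partial p_k|^2+|[\Phi,p_k]|^2\big)=c\,\deg(\pi^*V/V_k)$$
for a fixed constant $c>0$. Now $\pi^*V/V_k$ is a subsheaf of $\pi^*(V\otimes K_X^k)$. The maximal slope of the bundle underlying a semistable Higgs bundle of rank $n$ and degree zero is bounded \cite{n}, and $\pi^*$ preserves Harder--Narasimhan filtrations. So the right hand side is bounded in terms of $n$ and $g$.
\end{proof}

We now describe the rescaling that will be used in Sections 3 and 5. Fix $\mu\in\{0,1\}$. The case $\mu=0$ will handle $\mdol$, and the case $\mu=1$ will handle $\mdr$. For $s\in\rr$ define a homeomorphism $\kappa_s$ of $\mm$ by
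$$e^{-s}\cdot\tau(z,\mu)=\tau(\kappa_s(z),\mu e^{-s}).$$
The complex structure over $\lambda=\mu e^{-s}$ is $L_s=aI+bJ$, and its holomorphic symplectic form is $\Omega_s=a\omega_J-b\omega_I+i\omega_K$, where
$$a=\frac{1-\lambda^2}{1+\lambda^2},\qquad b=\frac{2\lambda}{1+\lambda^2},\qquad \frac{da}{ds}=b^2,\qquad \frac{db}{ds}=-ab.$$
Note that $0\le a\le1$ for $s\ge0$. Put $c(s)=\exp(-\int_0^sa)$. By (S1), the circle action on $\ms\times\cc$ is generated by $(\xi,i\lambda)$. Applying the complex structure, we see that $\kappa_s$ is the flow of the time-dependent vector field $L_s\xi$.

\begin{lemma}\label{flow}
On any hyperk\"ahler manifold with a function $E$ satisfying \eqref{pot}, let $\kappa_s$ be the local flow of $L_s\xi$. On its domain, $\kappa_s$ is holomorphic from $L_0$ to $L_s$, and
$$\kappa_s^*\Omega_s=c(s)\,\Omega_0,\qquad \frac{d}{ds}(E\circ\kappa_s)=-a\,|Y|^2\circ\kappa_s,\qquad \kappa_s^*\omega_{L_s}=a(s)F+dd^c_{L_0}P_s,$$
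where
$$P_s=E\circ\kappa_s+a(s)\int_0^s\big(|Y|^2-E\big)\circ\kappa_\sigma\,d\sigma .$$
\end{lemma}
\begin{proof}
Write $L=L_s$. Since $\Omega_s$ has type $(2,0)$ for $L$, its Lie derivative along $L\xi$ is $i\,d\iota_\xi\Omega_s=-\omega_J-ia\omega_K$. Adding $d\Omega_s/ds=b^2\omega_J+ab\,\omega_I$ gives $-a\Omega_s$. This proves the first formula. A holomorphic symplectic form determines the complex structure, so $\kappa_s$ is holomorphic. The second formula holds because $L\xi=-aY-bKY$.

Finally, $\iota_\xi F=d(|Y|^2-E)$. As $F$ has type $(1,1)$, its Lie derivative along $L\xi$ is $dd^c_L(|Y|^2-E)$. Integrating in $s$ and using $\omega_L=aF+dd^c_LE$, we get the third formula.
\end{proof}

Together with Proposition \ref{gradient}, the second formula gives
\begin{equation}\label{decay}
c(s)^2E\le E\circ\kappa_s\le c(s)^2E+C_0\qquad\text{on }\mm,\text{ for }s\ge0.
\end{equation}

\section{Volume growth of algebraic subvarieties}
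In this section and the next two, $Z$ is a generically stable hyperk\"ahler subvariety of dimension $d=2m$. Here we prove the following part of Theorem \ref{volume}.

\begin{theorem}\label{growth}
If $Z$ is algebraic for one of the three structures, then it satisfies \eqref{V}. If $Z$ satisfies \eqref{V}, then it is algebraic in $\mb$, of degree bounded in terms of the constant in \eqref{V}.
\end{theorem}

The degree refers to a fixed closed embedding $(x_1,\dots,x_N):\mb\to\cc^N$ given by trace functions. Put $u=1+\log(1+\sum|x_j|^2)$.

\begin{lemma}\label{size}
There is a constant $C_1$ such that $u\le C_1(1+\sqrt E)$ and $E\le C_1u^2$ on $\mm$.
\end{lemma}
\begin{proof}
This is well known. The Bochner inequality $\Delta|\Phi|^2\ge-C|\Phi|^2$ gives $\sup|\Phi|\le C\sqrt E$. The flat connection differs from a unitary one by $\Phi+\Phi^*$, so the monodromy along a fixed loop has operator norm at most $\exp(C\sqrt E)$. This is the first inequality.

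For the second, fix generators $\gamma_j$ of $\pi_1(X)$, closed under inversion. Conjugate a semisimple representation $\rho$ so that the tuple $(\rho(\gamma_j))$ has minimal norm. On the cone of minimal tuples of matrices, the homogeneous invariants of positive degree vanish simultaneously only at the origin. Hence $\log\|\rho(\gamma_j)\|\le Cu$. So the generators move the base point of the symmetric space of $G$ by at most $Cu$. Taking centers of mass with a fixed partition of unity, we get an equivariant map from the universal cover of $X$ with Lipschitz constant at most $Cu$. The harmonic metric minimizes the energy of such maps, and its energy is a fixed multiple of $E$.
\end{proof}

Let $\nn\to\aaa^1$ be the pull-back of $\mhod$ under $t\mapsto\lambda=\mu t$. Thus $\nn=\mdol\times\aaa^1$ if $\mu=0$, and $\nn=\mhod$ if $\mu=1$. We identify $\nn$ with $\mm\times\cc$ by means of $\tau$. The fiber $\nn_1$ over $t=1$ is $\mdol$ or $\mdr$, respectively. Consider the orbit
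$$\widehat Z=\cc^*\cdot(Z\times\{1\})\subset\nn.$$
It is a closed analytic subset of $\{t\ne0\}$, of pure dimension $d+1$. Its fiber over $t=e^{-s+i\theta}$ is $e^{i\theta}\kappa_s(Z)$.

\begin{lemma}\label{cone}
$Z$ is algebraic in $\nn_1$ if and only if the closure of $\widehat Z$ in $\nn$ is analytic.
\end{lemma}
\begin{proof}
If $Z$ is algebraic, so are $\widehat Z$ and its closure. Conversely, suppose that the closure is analytic. Being $\cc^*$-stable, it descends to a closed analytic subset of the proper quotient in (S3), which is algebraic by GAGA. The quotient contains $\nn_1$ as an open subset, and the intersection with $\nn_1$ is $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
We begin with the Betti structure, and work on a resolution of $Z$ for $J$. There $E$ and $u$ are continuous, proper and plurisubharmonic. Their Monge--Amp\`ere measures do not charge proper analytic subsets, and by \eqref{pot} the measure $(dd^cE)^d$ is $d!$ times the volume on $Z^\circ$. We use the comparison principle \cite{bt}: if $v$ and $w$ are continuous plurisubharmonic functions on a complex manifold and $\{v<w\}$ is relatively compact, then
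$$\int_{\{v<w\}}(dd^cw)^d\le\int_{\{v<w\}}(dd^cv)^d .$$

Assume \eqref{V}. For $R\ge1$, Lemma \ref{size} gives $\{E<Ru\}\subset\{E\le C'R^2\}$. Hence
$$R^d\int_{\{E<Ru\}}(dd^cu)^d\le\int_{\{E\le C'R^2\}}(dd^cE)^d\le C''R^d .$$
Letting $R\to\infty$, we get $\int_Z(dd^cu)^d\le C''$. So $Z$ has finite Fubini--Study volume. By the theorems of Bishop \cite{bi} and Chow, its closure in $\mathbb P^N$ is algebraic, and this volume bounds its degree.

Assume that $Z$ is algebraic in $\mb$. On $\{u<2R\}$ consider $v=5C_1R(u-R)$. By Lemma \ref{size}, the set $\{v<E\}$ is relatively compact in $\{u<2R\}$, and it contains $\{u<R\}$. Hence
$$\int_{\{u<R\}}(dd^cE)^d\le(5C_1R)^d\int_Z(dd^cu)^d .$$
The last integral is finite, and \eqref{V} follows from $u\le C_1(1+\sqrt E)$.

Finally, assume that $Z$ is algebraic in $\nn_1$. Given a large $r$, choose $s\ge0$ with $c(s)^2r=1$. The volume form of $Z^\circ$ is a constant multiple of $(\Omega_0\wedge\bar\Omega_0)^m$. By Lemma \ref{flow} and \eqref{decay},
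$$\int_{Z^\circ\cap\{E\le r\}}(\Omega_0\wedge\bar\Omega_0)^m\le r^m\int_{\kappa_s(Z^\circ)\cap\{E\le1+C_0\}}(\Omega_s\wedge\bar\Omega_s)^m .$$
We have to bound the last integral as $s\to\infty$. By compactness, this is a local question near a point of $\nn$ with $t=0$. By (S2), we may identify a neighborhood of this point with an open subset of $\mdol\times\aaa^1$, compatibly with $t$.

The form $(1+\lambda^2)\Omega_s$ is the restriction to a fiber of the relative holomorphic form
$$(\omega_J+i\omega_K)-2\lambda\omega_I-\lambda^2(\omega_J-i\omega_K)$$
on the twistor space. The product structure makes it an absolute $2$-form on the stable locus. The variety $\mdol$ is normal \cite[II, \S11]{s3}. Since $g\ge3$, the locus of sums of two Higgs bundles of ranks $n_1,n_2$ has codimension $4n_1n_2(g-1)-2\ge6$. By Flenner's theorem \cite{f}, a holomorphic $2$-form defined outside codimension four on a normal variety extends to a resolution. So our form extends, and is locally bounded on the resolution.

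It now suffices to bound, on compact subsets of the resolution, the volumes of the fibers of $t$ on the strict transform of the closure of $\widehat Z$. These are locally bounded, because the strict transform is an analytic set of pure dimension $d+1$ with no component contained in a fiber.
\end{proof}

\begin{rmk}\label{example}
Non-algebraic hyperk\"ahler subvarieties exist already for $G=\cc^*$. Here $\mm$ is the quotient of the quaternionic vector space $H^1(X,\cc)$ by $H^1(X,2\pi i\zz)$. A general quaternionic line meets $H^1(X,i\rr)$ only at the origin, so it embeds in $\mm$ as a closed hyperk\"ahler submanifold with $m=1$. On it, $E$ is a positive definite quadratic form, and the volume of $\{E\le r\}$ grows like $r^2$.
\end{rmk}

\section{A Liouville theorem}
For a function $\varphi$ on a hyperk\"ahler manifold and a quaternionic line $\ell$ in a tangent space, let $\Delta_\ell\varphi$ be the trace of the Hessian of $\varphi$ on $\ell$. Following Alesker and Verbitsky \cite{av}, call $\varphi$ {\it quaternionic plurisubharmonic} if $\Delta_\ell\varphi\ge0$ for all $\ell$. Bounded non-constant functions of this kind exist on $\rr^4$, for instance $-1/(1+|x|^2)$. Condition \eqref{V} rules them out.

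\begin{theorem}\label{liouville}
Suppose $Z$ satisfies \eqref{V} and $m\ge1$. Let $S\subset Z^\circ$ be a closed subset of zero $(2d-2)$-dimensional Hausdorff measure. Then every bounded smooth quaternionic plurisubharmonic function $\varphi$ on $Z^\circ\setminus S$ is locally constant.
\end{theorem}

For $m>1$, condition \eqref{V} is too weak to make the Laplacian of $Z^\circ$ parabolic by the usual cutoff argument. We use another elliptic operator instead.

\begin{proof}
In this proof, $Y$ and $H$ are the gradient and the Hessian of $E$ on $Z^\circ$. They satisfy the identities following \eqref{pot}, and $|Y|^2\le2E$. Put $w=1+E$, and define symmetric endomorphisms of the tangent bundle by
$$Q=|Y|^2\id-\sum_{L\in\{1,I,J,K\}}LY\otimes LY,\qquad A=w^{1-m}\id-\tfrac12w^{-m}Q .$$
Thus $Q$ is $|Y|^2$ times the projection onto the orthogonal complement of the quaternionic span of $Y$. It follows that $A$ commutes with $I,J,K$, and that $w^{-m}\le A\le w^{1-m}$.

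We have $\dv Y=2m$ and $\dv(LY)=0$ for $L=I,J,K$. Moreover,
$$\sum_{L\in\{1,I,J,K\}}\nabla_{LY}LY=(H+IHI+JHJ+KHK)Y=2HY-2Y,$$
and $\nabla|Y|^2=2HY$. Hence $\dv Q=-(2m-2)Y$. Since $QY=0$, we obtain
$$\dv A=(1-m)w^{-m}Y+(m-1)w^{-m}Y=0 .$$
At each point, $A$ is a positive combination of projections onto quaternionic lines. So $\dv(A\nabla\varphi)\ge0$. We may assume $0\le\varphi\le1$. Multiplying by $\chi^2\varphi$ and integrating by parts gives
\begin{equation}\label{cacc}
\int\chi^2\langle A\nabla\varphi,\nabla\varphi\rangle\le4\int w^{1-m}|\nabla\chi|^2
\end{equation}
for every Lipschitz function $\chi$ with compact support in $Z^\circ\setminus S$. The set $S$ has zero capacity, so \eqref{cacc} holds for $\chi$ with compact support in $Z^\circ$.

\begin{claim}
Inequality \eqref{cacc} holds when $\chi$ is a compactly supported Lipschitz function of $E$.
\end{claim}
\begin{proof}[Proof of Claim]
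By Theorem \ref{growth}, $Z\setminus Z^\circ$ is the common zero set of regular functions $f_j$ on $\mb$. The function $v=\log\sum|f_j|^2$ is subharmonic on $Z^\circ$. Let $\chi_1$ be a compactly supported smooth function of $E$, equal to $1$ on the support of $\chi$. After subtracting a constant, $v\le-1$ on the support of $\chi_1$. Test $\Delta v\ge0$ against $\chi_1^2\max(0,|v|^{-1}-k^{-1})$, which has compact support in $Z^\circ$. We get
$$\int_{\{v>-k\}}\chi_1^2\,\frac{|\nabla v|^2}{v^2}\le4\int|\nabla\chi_1|^2<\infty$$
for all $k$. So $\log|v|$ has finite Dirichlet integral on the support of $\chi$. There, the functions $\zeta_k=\min(1,\max(0,k-\log|v|))$ vanish near $Z\setminus Z^\circ$ and increase to $1$, and their Dirichlet integrals tend to zero. Apply \eqref{cacc} to $\chi\zeta_k$ and let $k\to\infty$.
\end{proof}

Take $\chi=\max(0,1-k^{-1}\log w)$. Then $|\nabla\chi|^2\le2k^{-2}w^{-1}$, so the right hand side of \eqref{cacc} is at most
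$$\frac{8}{k^2}\int_{\{w\le e^k\}}w^{-m}.$$
By \eqref{V} this is $O(1/k)$. Letting $k\to\infty$, we conclude that $\nabla\varphi=0$.
\end{proof}

From here on $Y$ denotes again the gradient on $\ms$. Along $Z^\circ$ we split it into its tangent and normal parts, $Y=Y_Z+Y^\perp$.

\begin{prop}\label{constant}
If $Z$ satisfies \eqref{V}, then $|Y^\perp|$ is constant on $Z^\circ$. Consequently $|Y_Z|^2-2E$ is bounded.
\end{prop}
\begin{proof}
Let $\eta=IY^\perp$ be the normal part of the Killing field $\xi$. Let $\ell$ be a quaternionic line tangent to $Z^\circ$, with orthonormal basis $(e_j)=(v,Iv,Jv,Kv)$. Since $Z^\circ$ is totally geodesic, $\nabla_v\eta$ is the normal part of $I(H-\frac12)v$, which is quaternion-linear in $v$. Hence the four vectors $\nabla_{e_j}\eta$ are orthogonal and have a common length $\beta$.

As $\xi$ is a Killing field, $\sum_j\nabla^2_{e_j,e_j}\eta$ is the normal part of $\sum_jR(e_j,\xi)e_j$, where $R$ is the curvature of $\ms$. This sum vanishes. Indeed, the Bianchi identity gives
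$$R(v,\xi)v+R(Iv,\xi)Iv=-IR(v,Iv)\xi,$$
and the right hand side changes sign when $v$ is replaced by $Jv$.

So $\rho=|\eta|^2$ satisfies $\Delta_\ell\rho=8\beta^2$ and $\sum_j(e_j\rho)^2\le4\beta^2\rho$. Therefore
$$\Delta_\ell\Big(\frac{-1}{1+\rho}\Big)\ge\frac{8\beta^2}{(1+\rho)^2}-\frac{8\beta^2\rho}{(1+\rho)^3}\ge0 .$$
By Theorem \ref{liouville}, $\rho$ is constant. The last assertion follows from Proposition \ref{gradient}.
\end{proof}

\section{Rescaling}
The homeomorphism $\kappa_s$ does not preserve the hyperk\"ahler structure of $\mm$. The main point of this section is that it nevertheless preserves the class of subvarieties under study.

\begin{prop}\label{rescale}
Suppose $Z$ satisfies \eqref{V}. Then $Z_s=\kappa_s(Z)$ is a generically stable hyperk\"ahler subvariety for every $s\in\rr$. For $s\ge0$ it satisfies \eqref{V} with the same constant as $Z$.
\end{prop}
\begin{proof}
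We use induction on $d$, the case $d=0$ being clear. Fix $s$. We will compare $\kappa_s$ with the local flow $\kappa'_s$ on $Z^\circ$ which Lemma \ref{flow} attaches to the restriction of $E$. Let $U\subset Z^\circ$ be the image of $\kappa'_s$. It is open.

\begin{claim}
The set $Z^\circ\setminus U$ has zero $(2d-2)$-dimensional Hausdorff measure.
\end{claim}
\begin{proof}[Proof of Claim]
Let $\mathcal Z$ be the normalization of $\tau(Z\times\cc)$, and let $B\subset\mathcal Z$ be the complement of $Z^\circ\times\cc$. By Lemma \ref{twistor}, $B$ is analytic and its fibers over $\cc$ have dimension at most $d-2$. The Killing field $IY_Z$ rotates the complex structures of $Z^\circ$ with unit speed. So $(IY_Z,i\lambda)$ is a real holomorphic vector field on $Z^\circ\times\cc$, and so is its image under the complex structure. The flow of the latter field, started in the fiber over $\mu$, is $\kappa'_\sigma$.

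By normality this field extends to $\mathcal Z$, where it has a local flow. A trajectory through a point outside $B$ is real analytic, so it meets $B$ at isolated times only. At all other times, $|dE/d\sigma|\le2E$ along it. Since $(E,\lambda)$ is continuous and proper on $\mathcal Z$, such a trajectory exists for all time.

Thus every point of $Z^\circ\setminus U$ is the image, under the flow for time $s-\sigma$, of a point $q\in B$ with $\lambda(q)=\mu e^{-\sigma}$, for some $\sigma$ between $0$ and $s$. The pairs $(\sigma,q)$ form a semianalytic set of real dimension at most $2d-3$, and the flow is real analytic. The claim follows.
\end{proof}

Put $L=L_s$, and consider the $L$-holomorphic map
$$f=\kappa_s\circ(\kappa'_s)^{-1}:U\longrightarrow\ms.$$
Let $P_s$ and $P'_s$ be the potentials of Lemma \ref{flow} for the two flows, and set $\varphi=(P_s-P'_s)\circ(\kappa'_s)^{-1}$. The form $F$ of $Z^\circ$ is the restriction of the form $F$ of $\ms$. Hence
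$$f^*\Omega_s=\Omega_s,\qquad f^*\omega_L=\omega_L+dd^c_L\varphi .$$

The function $\varphi$ is bounded. Indeed, by Propositions \ref{gradient} and \ref{constant}, the squared norm of the gradient is $2E+O(1)$ both on $\ms$ and on $Z^\circ$. So along either flow, the energy at time $\sigma$ is $c(\sigma)^2E+O(1)$. It follows that $P_s$ and $P'_s$ are both equal to
$$\Big(c(s)^2+a(s)\int_0^sc(\sigma)^2d\sigma\Big)E+O(1),$$
where the bound depends on $s$ but not on the point.

The function $\varphi$ is also quaternionic plurisubharmonic. Let $v$ be a unit tangent vector, and let $\ell$ be the quaternionic line with basis $v,Lv,Kv,LKv$. Since $f$ preserves $\omega_K=\operatorname{Im}\Omega_s$, we have $\langle Kf_*v,f_*Kv\rangle=1$. Hence
$$\Delta_\ell\varphi=dd^c_L\varphi(v,Lv)+dd^c_L\varphi(Kv,LKv)=|f_*v|^2+|f_*Kv|^2-2=|Kf_*v-f_*Kv|^2 .$$

By Theorem \ref{liouville}, $\varphi$ is locally constant, so $f_*$ commutes with $K$. The tangent spaces of $f(U)$ are therefore stable under $L$ and $K$. The Claim, applied with the direction of time reversed, shows that the domain of $\kappa'_s$ is dense in $Z^\circ$. So $f(U)$ is dense in $\kappa_s(Z^\circ)$, and $\kappa_s(Z^\circ)$ is a hyperk\"ahler submanifold.

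By Theorem \ref{growth}, $Z$ is algebraic in $\mb$, and hence so is $Z\setminus Z^\circ$. The components of $Z\setminus Z^\circ$ are thus images, under direct sum maps, of generically stable subvarieties satisfying \eqref{V}. The direct sum maps commute with $\kappa_s$. By induction, $\kappa_s(Z\setminus Z^\circ)$ is analytic in $\mb$ and in $\mdol$, of dimension at most $d-2$. By the Remmert--Stein theorem, $Z_s$ is a hyperk\"ahler subvariety.

The volume form of $Z_s^\circ=\kappa_s(Z^\circ)$ is a constant multiple of $(\Omega_s\wedge\bar\Omega_s)^m$, so $\kappa_s$ multiplies volumes on $Z^\circ$ by $c(s)^{2m}$. For $s\ge0$ we have $c(s)\le1$, and \eqref{decay} gives
$$\vol\big(Z_s^\circ\cap\{E\le r\}\big)\le c(s)^{2m}\,C\big(1+c(s)^{-2}r\big)^m\le C(1+r)^m .$$
This finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
By Theorem \ref{growth} and Lemma \ref{cone}, it remains to show that \eqref{V} makes the closure of $\widehat Z$ in $\nn$ analytic, for $\mu=0$ and for $\mu=1$. By Bishop's theorem \cite{bi}, it is enough that $\widehat Z$ have finite volume near each point with $t=0$, in a local embedding of $\nn$. By Lemma \ref{lipschitz}, we may compute this volume with the product metric of $\ms\times\cc$.

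By Propositions \ref{rescale} and \ref{constant}, for $s\ge0$ the normal part of $Y$ along $Z_s^\circ$ has constant length $\nu(s)$. Fix $z\in Z^\circ$. Then $\nu(s)^2\le|Y|^2(\kappa_sz)\le2E(z)$, and by Lemma \ref{flow},
$$\int_0^\infty a(s)\nu(s)^2\,ds\le\int_0^\infty a(s)|Y|^2(\kappa_sz)\,ds\le E(z).$$
Since $a(s)\to1$, the function $\nu^2$ is integrable on $[0,\infty)$.

The fiber of $\widehat Z$ over $t=e^{-s+i\theta}$ is $e^{i\theta}Z_s$, and $e^{i\theta}$ acts isometrically. At $\theta=0$, the derivatives of the action in $\theta$ and in $s$ are $(\xi,it)$ and $(L_s\xi,-t)$. The parts of these vectors orthogonal to the fiber have squared length $\nu(s)^2+e^{-2s}$. So the part of $\widehat Z$ on which $|t|\le1$ and $E\le r$ has volume at most
$$2\pi\,C(1+r)^m\int_0^\infty\big(\nu(s)^2+e^{-2s}\big)\,ds<\infty ,$$
as required.
\end{proof}

As explained in Section 2, Theorem \ref{main} follows.

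\begin{proof}[Proof of Corollary \ref{cor}]
Finite maps induced by homomorphisms and pull-backs commute with $\cc^*$, and components are topological. So in both parts we may assume that $X$ and $G$ are as in Section 2, and that $Z$ meets $\ms$.

(a) The action of $i\in\cc^*$ carries $J$ to $\pm K$. Hence the smooth locus of $Z\cap\ms$ is a hyperk\"ahler submanifold. The components of its complement in $Z$ are stable under the circle, so they are analytic in $\mdol$ by induction on the dimension. By the Remmert--Stein theorem, $Z$ is analytic in $\mdol$, and therefore $\cc^*$-stable. For $\mu=0$ the closure of $\widehat Z$ is then $Z\times\aaa^1$. Now apply Lemma \ref{cone} and Theorem \ref{main}.

(b) By Proposition \ref{rescale} with $\mu=0$, each $tZ$ is a hyperk\"ahler subvariety. It is algebraic in $\mdol$, hence for all three structures. The limit $Z_\infty$ of the $tZ$ as $t\to0$ is the fiber over $0$ of the closure of $\widehat Z$, so it is algebraic in $\mdol$. For $|t|\le1$, the varieties $tZ$ have bounded degree in $\mb$, by Proposition \ref{rescale} and Theorem \ref{growth}. So $Z_\infty$ is algebraic in $\mb$ as well, and Theorem \ref{main} applies to its components.
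\end{proof}

\section{Appendix}
Here we supply the two auxiliary estimates used above. Matrices carry the Hilbert--Schmidt norm.

\begin{lemma}\label{matrix}
Let $T$ be an $n\times n$ matrix with eigenvalues $\eta_j$, and let $\delta^2=|T|^2-\sum|\eta_j|^2$. There is a matrix $T'$ commuting with $T^*$ such that $|T'-T|\le C\delta$, where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
In a unitary basis $T$ is upper triangular, and $\delta$ is the norm of its strictly upper triangular part. If $\delta=0$, take $T'=T$. Otherwise, join two eigenvalues when their distance is at most $\delta$, and call the connected components clusters. Pick one eigenvalue in each cluster. Let $h$ be the locally constant function near the spectrum whose value near a cluster is the complex conjugate of the chosen eigenvalue. Then $|h(\eta_j)-\bar\eta_j|\le n\delta$.

A divided difference of $h$ of order $k\ge1$ at eigenvalues vanishes if all its nodes lie in one cluster. If not, two of the nodes are more than $\delta$ apart. By induction on $k$, it is bounded by $(2n+1)(2/\delta)^{k-1}$. For $i<j$ we have
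$$h(T)_{ij}=\sum_{i=i_0<\dots<i_k=j}T_{i_0i_1}\cdots T_{i_{k-1}i_k}\,h[\eta_{i_0},\dots,\eta_{i_k}].$$
So $|h(T)-T^*|\le C\delta$, and we take $T'=h(T)^*$.
\end{proof}

\begin{lemma}\label{lipschitz}
Let $f$ be a holomorphic function on an open subset of $\mhod$, and let $W$ be a compact subset of its domain. Then the differential of $f\circ\tau$ is bounded on $\tau^{-1}(W)\cap(\ms\times\cc)$, for the product metric.
\end{lemma}
\begin{proof}
We give the argument for $G=\GL_n$; for a product it applies to each factor. Take a sequence of unit tangent vectors at points $(z_j,\lambda_j)$ of this set. It suffices to find a subsequence along which the derivatives of $f\circ\tau$ converge.

The energies are bounded. After passing to a subsequence and applying unitary gauge transformations, the $\lambda_j$ converge, and the harmonic bundles $z_j$ converge smoothly to a harmonic bundle, possibly reducible (\cite{h1}, \cite[II, \S7]{s3}). The components of our vectors along $\ms$ are harmonic $1$-forms of $L^2$ norm at most one. By elliptic estimates, a subsequence of these converges smoothly too. The formula in (S1) now gives a smoothly convergent sequence of $\lambda$-connections $(V_j,\nabla_j)$ together with first order deformations, and the limit is semistable.

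The space $\mhod$ is a good quotient of a scheme $\mathcal Q$ parametrizing semistable $\lambda$-connections $(V,\nabla)$ with a basis of $H^0(X,V(k))$, where $k$ is fixed and so large that $H^1(X,V(k))$ always vanishes \cite[I, \S\S3--4]{s3}. Because $H^1$ vanishes at the limit, the $\bar\partial$-operators of the $V_j(k)$ have convergent right inverses. So we can choose bases, together with their first order deformations, that converge smoothly.

The scheme $\mathcal Q$ is locally closed in a relative Grassmannian over $\aaa^1$. A point is sent to the kernel of a linear map of constant rank, obtained by applying differential operators of bounded order in $\nabla$ to the basis. Our data therefore define a convergent sequence of tangent vectors to $\mathcal Q$. Near the limit point, the pull-back of $f$ is the restriction of a holomorphic function on the Grassmannian. Its derivatives along this sequence converge.
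\end{proof}

\begin{thebibliography}{99}

\bibitem{av} S. Alesker and M. Verbitsky, Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry, J. Geom. Anal. 16 (2006).

\bibitem{bbt} B. Bakker, Y. Brunebarbe and J. Tsimerman, The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms, arXiv:2408.16441.

\bibitem{bt} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).

\bibitem{bi} E. Bishop, Conditions for the analyticity of certain sets, Michigan Math. J. 11 (1964).

\bibitem{bw} N. Budur and B. Wang, Absolute sets and the Decomposition Theorem, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 53 (2020).

\bibitem{de} J.-P. Demailly, Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines, M\'em. Soc. Math. France 19 (1985).

\bibitem{f} H. Flenner, Extendability of differential forms on non-isolated singularities, Invent. Math. 94 (1988).

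\bibitem{ha} A. Haydys, HyperK\"ahler and quaternionic K\"ahler manifolds with $S^1$-symmetries, J. Geom. Phys. 58 (2008).

\bibitem{h1} N. J. Hitchin, The self-duality equations on a Riemann surface, Proc. London Math. Soc. (3) 55 (1987).

\bibitem{kw} A. Kapustin and E. Witten, Electric-magnetic duality and the geometric Langlands program, Commun. Number Theory Phys. 1 (2007).

\bibitem{n} N. Nitsure, Moduli space of semistable pairs on a curve, Proc. London Math. Soc. (3) 62 (1991).

\bibitem{o} A. Oswal, Bi-algebraicity in the rank one Riemann--Hilbert correspondence via o-minimality, arXiv:2204.06757.

\bibitem{pt} J. Pila and J. Tsimerman, Ax--Schanuel and the rank one Riemann--Hilbert correspondence, arXiv:2610.09714.

\bibitem{s1} C. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, J. Amer. Math. Soc. 1 (1988).

\bibitem{s2} C. Simpson, Subspaces of moduli spaces of rank one local systems, Ann. Sci. \'Ecole Norm. Sup. (4) 26 (1993).

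\bibitem{s3} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, II, Publ. Math. Inst. Hautes \'Etudes Sci. 79 and 80 (1994).

\bibitem{s4} C. Simpson, The Hodge filtration on nonabelian cohomology, in: Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997.

\bibitem{t} Q.-A. Tran, Rank two cohomology jump loci on projective varieties, arXiv:2610.36251.

\bibitem{v} M. Verbitsky, Deformations of trianalytic subvarieties of hyperk\"ahler manifolds, Selecta Math. (N.S.) 4 (1998).

\end{thebibliography}

\end{document}
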